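\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\x}{\mathbf x}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\ar}{\mathsf t}
\newcommand{\at}{\mathfrak a}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Regularity of waves inside strictly convex domains]
{Sharp $L^p$-regularity of the wave equation inside strictly convex domains}
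\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Dirichlet wave group of a compact $n$-dimensional Riemannian manifold with strictly convex boundary loses at most $(n-1)|1/p-1/2|$ derivatives in $L^p$, for all $1<p<\infty$ and at every fixed time. This is the order found by Miyachi and Peral in free space, and it cannot be lowered. Thus gliding rays, which are known to worsen the dispersive and Strichartz estimates, do not affect the fixed-time $L^p$-regularity. Endpoint estimates in Hardy and Besov-Lipschitz spaces are also obtained.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines how many derivatives a wave confined to a strictly convex domain can lose in $L^p$. Let $L=-\Delta$ be the Laplacian of an $n$-dimensional Riemannian manifold $M$, with the Dirichlet condition if there is a boundary. The problem is to find the least $m$ such that
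\begin{equation}\label{eq:problem}
\|e^{it\sqrt L}f\|_{L^p(M)}\lesssim \|(1+L)^{m/2}f\|_{L^p(M)}
\end{equation}
at a fixed time $t$. We first recall the results that bear most directly on this question.

For $M=\R^n$ and $1<p<\infty$, A. Miyachi \cite{Mi} and J. Peral \cite{Pe} showed in 1980 that the answer is
\[
m(p):=(n-1)\Big|\frac1p-\frac12\Big|.
\]
A. Seeger, C. Sogge and E. Stein \cite{SSS} proved the corresponding bound for Fourier integral operators, and hence for closed manifolds. A. Hassell and J. Rozendaal \cite{HR} later extended it to $C^{1,1}$ coefficients, for a range of $p$. These results do not cover boundaries, since the double of $M$ carries in general only a Lipschitz metric.

In 1994, H. Smith and C. Sogge \cite{SS1} obtained the order $m(p)$ \emph{outside} a strictly convex obstacle, where a ray meets the boundary at most once. \emph{Inside} a strictly convex domain, a ray that makes an angle $\theta$ with the boundary is reflected about $1/\theta$ times per unit time, and caustics accumulate at the boundary. Parametrices for this problem go back to G. Eskin \cite{Es} and to R. Melrose and M. Taylor \cite{MT}, but several Euclidean estimates are known to fail. This was shown for spectral clusters by D. Grieser \cite{Gr} and for Strichartz estimates by O. Ivanovici \cite{Iv}. For dispersion it was shown by Ivanovici, G. Lebeau and F. Planchon \cite{ILP}, see also \cite{ILLP,IS}.

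As for \eqref{eq:problem}, general results based on heat kernel bounds give the order $n|1/p-1/2|$, see \cite{DOS,BDD}. We know of no better bound in the literature for strictly convex domains, even for the disc. Here we close the gap, by proving \eqref{eq:problem} with $m=m(p)$ for every compact manifold with strictly convex boundary, in all dimensions and at all times.

Our method comes from the work of A. J. Castro, A. Israelsson, W. Staubach and M. Yerlanov \cite{CISY} on \emph{Schr\"odinger integral operators}. The phases of these operators are not homogeneous, but have bounded derivatives of order two and higher. We borrow two ideas from that paper. The first is to cut frequency space into balls of unit size and linearise the phase on each of them. The second is to prove the main estimate for an exponent below $1$ and interpolate with $L^2$, which makes the dyadic sum on an atom geometric and removes the need for an exceptional set.

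The link with our problem is as follows. In suitably scaled variables, one reflection at angle $\theta$ acts on the profile of a wave packet as a Schr\"odinger integral operator whose Hessian differs by $O(\theta)$ from that of the identity. We can therefore follow the packet through $1/\theta$ reflections without loss, as long as $\theta\gg\lambda^{-1/4}$, where $\lambda$ is the frequency. When $\theta\ll\lambda^{-1/5}$, a weighted $L^2$ estimate is already sufficient. These two ranges overlap.

Several other tools have earlier sources. The dyadic decomposition in the angle is taken from Smith and Sogge \cite{SS2}, and sums over reflections are central to \cite{ILP,ILLP}. Boundary layer scalings and the adiabatic invariant of whispering gallery waves are classical, see \cite{BB}. Our packet expansions are of the kind used in \cite{Ra,CR}, and the short-time kernel of Section \ref{sec:kernels} is modelled on that of D. Fujiwara \cite{Fu}.

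Section \ref{sec:def} contains the definitions and Section \ref{sec:main} the main results. In Section \ref{sec:decomp} the kernel of the wave group is split into a transversal, a multiply reflected and a gliding portion. Section \ref{sec:kernels} develops the wave packet calculus, and the three portions are estimated in Sections \ref{sec:trans}, \ref{sec:reflected} and \ref{sec:gliding}. The regularity theorems are deduced in Section \ref{sec:reg}, and their sharpness is the subject of Section \ref{sec:sharp}.

\section{Definitions and preliminaries}\label{sec:def}

\subsection{Notations}
Throughout, $M$ is a smooth, compact, connected Riemannian manifold of dimension $n\ge2$ with non-empty boundary, $L$ is its positive Dirichlet Laplacian, and $\Box:=\partial_t^2+L$. We write $D=-i\partial$ and $\jap{v}=(1+|v|^2)^{1/2}$. A norm without subscript is an $L^2$-norm, and $H^k$ is the usual $L^2$-Sobolev space, with $H^{-1}=(H^1_0)'$.

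A quantity is \emph{negligible} if it is $O(\lambda^{-N})$, where $N$ can be prescribed in advance. Asymptotic constructions are truncated after a number of steps depending on $N$.

We use the energy inequality
\begin{equation}\label{eq:energy}
\|(u,\partial_tu)(t)\|_{H^k\times H^{k-1}}\lesssim
\|(u,\partial_tu)(t_1)\|_{H^k\times H^{k-1}}+\int_{t_1}^t\|\Box u\|_{H^{k-1}}\dd t',
\end{equation}
for $k=0,1,2$ and $u$ vanishing on $\partial M$. When $k=2$, $\Box u$ is required to vanish there too. We also need the classical heat semigroup bounds
\begin{equation}\label{eq:heat}
\|e^{-L/\lambda^2}\|_{L^1\to L^2}\lesssim\lambda^{n/2},\qquad
\|\nabla e^{-L/\lambda^2}\|_{L^\infty\to L^\infty}\lesssim\lambda .
\end{equation}

\subsection{Strictly convex boundaries}
Points of $M$ are denoted by $\x$. In a collar of the boundary we write $\x=(x,y)$, where $x$ is the distance to $\partial M$ and $y\in\partial M$ is the nearest point. The principal symbol of $L$ then has the form
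\[
\xi^2+|\eta|_y^2+x\,\varkappa(x,y,\eta),
\]
with $\varkappa$ quadratic in $\eta$. At $x=0$, $\varkappa$ is twice the second fundamental form.

\begin{Def}
The boundary is strictly convex if its second fundamental form is positive definite. Equivalently, $\varkappa\ge c_0|\eta|_y^2$ in a thin collar, for some $c_0>0$.
\end{Def}

We assume this from now on. In Sections \ref{sec:decomp}--\ref{sec:gliding} we conjugate $L$ by a smooth positive function, so that in the collar the measure is $\mathrm dx\dd y$ and
\[
L=D_x^2+R(x,y,D_y).
\]
This only multiplies integral kernels by smooth positive factors.

Extend $x$ to a smooth function that is positive in the interior of $M$. Let $0\le\chi_0(x)\le1$ be supported in the collar and equal to $1$ near $x=0$, and put
\[
\Lambda:=(1-\Delta_{\partial M})^{1/2},\qquad \Box_0:=\partial_t^2+\chi_0\Lambda^2,\qquad
\A:=\Box-\Box_0=L-\chi_0\Lambda^2 .
\]
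On unit covectors the principal symbols satisfy
\begin{equation}\label{eq:A}
\sigma_2(\A)\gtrsim x,\qquad |\sigma_3([L,\A])|\lesssim x,\qquad \sigma_2(\A)|_{x=0}=\xi^2 .
\end{equation}

\subsection{Function spaces}
Let $\{\psi_j\}_{j\ge0}$ be a Littlewood-Paley partition of unity on $[0,\infty)$. The Sobolev and Besov-Lipschitz spaces of the Dirichlet problem are defined by the norms
\[
\|f\|_{H^{\gamma,p}_L}:=\|L^{\gamma/2}f\|_{L^p},\qquad
\|f\|_{B^\gamma_{p,q}}:=\big\|\{2^{j\gamma}\|\psi_j(\sqrt L)f\|_{L^p}\}_j\big\|_{\ell^q}.
\]
An \emph{atom} is either the constant $|M|^{-1}$, or a function $\at$ of mean zero that is supported in a ball $B\subset M$ and satisfies $|\at|\le|B|^{-1}$. The $\ell^1$-sums of atoms form the Hardy space $\mathcal H^1(M)$ of \cite{CW}.

\subsection{Schr\"odinger integral operators}
We need only the following property of the operators studied in \cite{CISY}. Write $W=(Z,\Upsilon)\in\R^{n-1}\times\R^{n-1}$.

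\begin{Lem}\label{lem:SIO}
Let $\vartheta(W)$ be real, with $\nabla\vartheta(0)=0$ and with bounded derivatives of all orders $\ge2$. Suppose that $|\partial^\nu b|\le C_\nu\jap W^{N_0}$ for all $\nu$. If $\theta$ is small in terms of $\sup|\vartheta''|$, then
\[
w\mapsto (2\pi)^{1-n}\int e^{iZ\cdot\Upsilon+i\theta\vartheta(W)}\,b(W)\,\widehat w(\Upsilon)\dd\Upsilon
\]
is continuous on $\mathscr S(\R^{n-1})$, with bounds depending only on those assumed.
\end{Lem}

\begin{proof}
Let $V=Z+\theta\nabla_\Upsilon\vartheta$. Since $|\nabla\vartheta|\lesssim|W|$, we have $\jap Z\lesssim\jap V\jap\Upsilon$. All derivatives of $V$ are bounded, so each integration by parts with $\jap V^{-2}(1+V\cdot D_\Upsilon)$ gains a factor $\jap V^{-1}$. Derivatives in $Z$ only increase $N_0$.
\end{proof}

\section{Main regularity results and applications}\label{sec:main}

In all the statements below, $\partial M$ is strictly convex and $t\neq0$ is fixed.

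\subsection{Regularity results}

\begin{Th}\label{thm:Lp}
For $1<p<\infty$, the operator $e^{it\sqrt L}L^{-m(p)/2}$ is bounded on $L^p(M)$. Moreover, $e^{it\sqrt L}L^{-(n-1)/4}$ is bounded from $\mathcal H^1(M)$ to $L^1(M)$.
\end{Th}

Given a smooth function $\beta$ supported in $[1/2,2]$, set
\[
T_\lambda:=e^{-it\sqrt L}\beta(\sqrt L/\lambda),\qquad\lambda\ge1,
\]
and let $K_\lambda(\x,\x')$ be its kernel. Our constants involve only finitely many derivatives of $\beta$.

\begin{Th}\label{thm:Besov}
For $1\le p\le\infty$ one has $\|T_\lambda\|_{L^p\to L^p}\lesssim\lambda^{m(p)}$. Consequently $e^{it\sqrt L}$ maps $B^{\gamma+m(p)}_{p,q}$ to $B^\gamma_{p,q}$ for all $\gamma\in\R$ and $0<q\le\infty$.
\end{Th}

\noindent\textbf{Outline of the proofs.} Both theorems are derived in Section \ref{sec:reg} from the kernel estimate below.

\subsection{A quasi-Banach kernel estimate}

\begin{Th}\label{thm:kernel}
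For every ball $B\subset M$ of radius $r\in[\lambda^{-1},\lambda^{-3/4}]$ there is a function $\Omega\ge0$ on $M$ such that
\begin{gather}
\int_M\Omega^{1/4}\lesssim r\,\lambda^{(n+1)/8},\label{eq:majorant}\\
\sup_{\x'\in B}\big\|(|K_\lambda(\cdot,\x')|-\Omega)_+\big\|_{L^1}\lesssim\lambda^{(n-1)/2-1/20}.\label{eq:rest}
\end{gather}
\end{Th}

\noindent\textbf{Outline of the proof.} The kernel is decomposed in \eqref{eq:split}. We take for $\Omega$ the sum of the majorants in Propositions \ref{prop:trans} and \ref{prop:reflected}. It satisfies \eqref{eq:majorant}, because $v\mapsto v^{1/4}$ is subadditive and the dyadic angles $\theta$ are summable. What is left is controlled by Lemma \ref{lem:elliptic} and Proposition \ref{prop:gliding}, which give \eqref{eq:rest}.

\subsection{Application to the Cauchy problem}
Applying Theorem \ref{thm:Lp} at the times $\pm t$, we get the following estimate.

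\begin{Cor}
Let $\Box u=0$, $u|_{\partial M}=0$, $u(0)=f_0$ and $\partial_tu(0)=f_1$. Then for $1<p<\infty$ and $\gamma\in\R$,
\[
\|u(t)\|_{H_L^{\gamma,p}}\le C_t\big(\|f_0\|_{H_L^{\gamma+m(p),p}}+\|f_1\|_{H_L^{\gamma+m(p)-1,p}}\big).
\]
\end{Cor}

\begin{Rem}
We do not track the constants as $t\to0$ or $t\to\infty$, and we treat only the Dirichlet condition.
\end{Rem}

\section{Decomposition of the kernel}\label{sec:decomp}

From now on the fixed time is called $t_0$, and $t$ is a variable. By complex conjugation we may assume that $t_0>0$. We shall choose a small dyadic number $\theta_0$, depending on $M$ and $t_0$, and then $\delta_0\ll\theta_0^2$. We may assume that $\lambda$ is large.

Let $e_j$ be an orthonormal basis of eigenfunctions, $Le_j=\lambda_j^2e_j$. For a source $f(t)=\int e^{-it\tau}f_\tau\dd\tau$ with $\tau\in[\lambda/2,2\lambda]$, put
\begin{equation}\label{eq:E}
\E f:=\int_\R\frac{\sin((t_0-t)\sqrt L)}{\sqrt L}f(t)\dd t
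=i\pi\sum_j\lambda_j^{-1}e^{-it_0\lambda_j}\langle f_{\lambda_j},e_j\rangle e_j .
\end{equation}
Thus $K_\lambda(\cdot,\x')=\E f$ when $f_\tau=(i\pi)^{-1}\tau\beta(\tau/\lambda)\delta_{\x'}$.

If the centre of $B$ is farther than $\delta_0$ from $\partial M$, we call the whole kernel \emph{transversal}. Otherwise let the centre be $(a_0,y_0)$, and use normal coordinates $y$ on $\partial M$ at $y_0$. A point $\x'=(a,\bar y)$ of $B$ satisfies $|a-a_0|+|\bar y|\lesssim r$, and we may assume $a>0$. For a bounded function $\Gamma$ define
\[
f[\Gamma]_\tau:=\lambda^n\beta_1(\tau/\lambda)\,\delta(x-a)\,\chi(y)\int_{\R^{n-1}}e^{i\tau\eta\cdot(y-\bar y)}\,\Gamma(\eta)\dd\eta .
\]
Here $\chi$ is a fixed cut-off to a small neighbourhood of $y_0$, and $\beta_1(v)=cv^n\beta(v)$, with $|c|\sim1$ chosen so that $K_\lambda(\cdot,\x')=\E f[1]$.

Suppose that $\Gamma$ is supported in $|\eta|\le2$ and $|\partial^\nu\Gamma|\lesssim\lambda^{3|\nu|/4}$. Then $f[\Gamma](t)$ is negligible and rapidly decreasing outside any fixed neighbourhood of $t=0$. Let $u$ be the \emph{forward solution} of $\Box u=f[\Gamma]$, given by Duhamel's integral over $(-\infty,t]$. It follows that $u$ is negligible for $t\le-1$, and that $\E f[\Gamma]-u(t_0)$ is negligible.

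Let $\psi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and set
\[
\Gamma_\theta(\eta):=\psi\big((1-|\eta|)/\theta^2\big),\qquad\varrho:=\lambda^{-4/9},\qquad c_1:=c_0/100 .
\]
Let $\theta_*$ be the least dyadic number with $\theta_*^2\ge\max(\varrho,c_1a_0)$. Summing over dyadic $\theta$, we have
\begin{equation}\label{eq:split}
K_\lambda(\cdot,\x')=\E f[1-\Gamma_{\theta_0}]+\sum_{\theta_*<\theta\le\theta_0}\E f[\Gamma_\theta-\Gamma_{\theta/2}]+\E f[\Gamma_{\theta_*}].
\end{equation}
These are the \emph{transversal}, \emph{multiply reflected} and \emph{gliding} portions. In the middle sum,
\begin{equation}\label{eq:range}
\lambda^{-2/9}\le\theta\le\theta_0,\qquad 0\le a/\theta^2\le1/c_1 .
\end{equation}
Part of the gliding portion can be discarded at once.

\begin{Lem}\label{lem:elliptic}
Suppose that $|\partial^\nu\Gamma|\lesssim\varrho^{-|\nu|}$, that $\Gamma=1$ for $|\eta|\ge2$, and that $(1+c_0a)|\eta|^2\ge1+\varrho$ on $\supp\Gamma$. Then $\E f[\Gamma]$ is negligible.
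\end{Lem}

\begin{proof}
Let $e=e_j$ and $\tau=\lambda_j\sim\lambda$. By \eqref{eq:E} it suffices to show that $\Gamma(\pm D_y/\tau)(\chi e)$ is negligible at $(a,\bar y)$. On a $c\varrho$-neighbourhood of $\{(a,\bar y)\}\times(\pm\supp\Gamma)$ we have
\[
|\eta|_y^2+x\varkappa-1\gtrsim\varrho\jap\eta^2 .
\]
Consider tangential operators $\Psi=\Psi(x,y,D_y/\tau)$, of any order in $\eta$, whose symbols are supported there and lose $\varrho^{-1}$ per derivative. Their symbolic calculus gains $(\tau\varrho^2)^{-1}\sim\lambda^{-1/9}$ at each step.

Write $\|v\|_\tau=\|v\|+\tau^{-1}\|\nabla v\|$. Since $\Psi e$ vanishes on $\partial M$, integration by parts in $x$ and G{\aa}rding's inequality in $y$ give, up to negligible terms,
\[
\varrho\|\Psi e\|_\tau^2\lesssim|\langle[\tau^{-2}L,\Psi]e,\Psi e\rangle|
\lesssim(\tau\varrho)^{-1}\|\widetilde\Psi e\|_\tau\|\Psi e\|_\tau .
\]
Here $\widetilde\Psi$ is of the same kind and is elliptic on the support of $\Psi$. Iteration shows that $\|\Psi e\|_\tau$ is negligible. As the order in $\eta$ is arbitrary, Sobolev embedding in $x$ and in $y$ gives the claim.
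\end{proof}

If $c_1a_0\ge\varrho$, then $|\eta|\ge1-8c_1a_0$ on $\supp\Gamma_{\theta_*}$ and $c_0a\ge50c_1a_0$, so the entire gliding portion is negligible. Otherwise the lemma allows us to multiply $\Gamma_{\theta_*}$ by $\psi((|\eta|-1)/\theta_*^2)$. What remains of the gliding portion is $\E f[\Gamma]$, where, with $\theta=\theta_*$,
\begin{equation}\label{eq:gliding}
\theta\sim\lambda^{-2/9},\quad a\lesssim\theta^2,\quad
\supp\Gamma\subset\{||\eta|-1|\le2\theta^2\},\quad|\partial^\nu\Gamma|\lesssim\theta^{-2|\nu|}.
\end{equation}

\section{Estimates for phases and kernels}\label{sec:kernels}

In this section $\theta$ is as in \eqref{eq:range}, and
\[
h:=\frac1{\tau\theta^2},\qquad\hbar:=\frac h\theta,\qquad\eps:=(\lambda\theta^4)^{-1/2}\le\lambda^{-1/18}.
\]
The values of $h,\hbar$ at $\tau=\lambda$ are $h_0,\hbar_0$. Note that
\begin{equation}\label{eq:scales}
\sqrt{h_0}=\theta\eps,\qquad\hbar_0=\theta\eps^2,\qquad\theta\sqrt{h_0}=\lambda^{-1/2}.
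\end{equation}
In formulas for phases and symbols, $O(\theta)$ means $\theta$ times a function with uniformly bounded derivatives of all orders.

\subsection{The boundary layer}
Fix a unit speed geodesic of $\partial M$ starting at $y_0$. Let $(s,y')\in\R\times\R^{n-2}$ be Fermi coordinates along it, for $-2\le s\le t_0+3$. In these coordinates the metric of $\partial M$ is Euclidean up to $O(|y'|^2)$. The chart is an immersion of bounded multiplicity, and functions are transferred to $M$ by summing over preimages. All bounds will be uniform in the geodesic.

Put $x=\theta^2X$, $y'=\theta Y$ and $z=(s,Y)$, with dual variable $\zeta=(\zeta_1,\zeta')$. To a function $U_\tau(X,z)$ we associate the wave
\[
\W U(t):=\int e^{i\tau(s-t)}U_\tau\dd\tau .
\]
Conjugation by $e^{i\tau s}$ turns $\tau^{-1}(D_x,D_s,D_{y'})$ into $(\theta\hbar D_X,\,1+\theta^2hD_s,\,\theta hD_Y)$. Hence
\begin{equation}\label{eq:P}
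\Box\W U=\W\big((\tau\theta)^2PU\big),\qquad P=(\hbar D_X)^2+(Q+hQ_1+h^2Q_2)(X,z,hD_z).
\end{equation}
The symbols $Q,Q_1,Q_2$ are polynomials in $\zeta$ and are smooth in $(X,z,\theta)$ up to $\theta=0$. We extend the coefficients of $L$ smoothly to $x<0$. The symbol $Q$ is real, and
\[
Q=\kappa(s)X-\mu(z,\zeta)+O(\theta),\qquad\mu:=-2\zeta_1-|\zeta'|^2-k_s(Y),
\]
where $k_s$ is a quadratic form and $\kappa(s)\ge c_0$ by strict convexity.

Choose $0<\mu_-<\mu_+$ so that $2\mu_-\le\mu_0(\kappa(s)/\kappa(0))^{2/3}\le\mu_+/2$ for all $s$ and all $\mu_0\in[1/2,4]$. We shall work in the compact region
\[
\U:=\{-1\le s\le t_0+2,\ |Y|+|\zeta'|\le1,\ \mu_-\le\mu\le\mu_+\}.
\]

\subsection{Wave packets}
A \emph{profile} is a smooth function $w(\tau,Z)$, supported in $\lambda/2\le\tau\le2\lambda$, for which all the norms
\[
\|w\|_{(N)}:=\sum_{j\le N}\sup_\tau\sum_{\mathsf w}\|\mathsf w\,(\lambda\partial_\tau)^jw\|_{L^2(\R^{n-1})}
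\]
are finite. Here $\mathsf w$ runs over the words of length at most $N$ in the operators $Z_i,D_{Z_i}$. An operator $E$ is \emph{bounded on profiles} if $\|Ew\|_{(N)}\le C_N\|w\|_{(N')}$ for all $N$, with $N'$ depending on $N$.

\begin{Def}
The packet with centre $\rho=(z_*,\zeta_*)$, action $\Theta\in\R$ and profile $w$ is
\[
g_\tau(z)=e^{i(\Theta+\zeta_*\cdot(z-z_*))/h}\,w\big(\tau,(z-z_*)/\sqrt h\big),
\]
where $\rho$ and $\Theta$ do not depend on $\tau$. It has size $A$ if $\|w\|_{(N)}\le C_NA$ for all $N$. Its arrival time is $\ar:=s_*+\theta^2\Theta$.
\end{Def}

Let $g$ have size $1$ and centre in $\U$, and put $\Phi=s+\theta^2(\Theta+\zeta_*\cdot(z-z_*))$. Then $|\Phi-\ar|\lesssim|z-z_*|$ and $\partial_s\Phi\sim1$. Integration by parts in $\tau$ gives
\begin{equation}\label{eq:plate}
|\W g(t,z)|\lesssim\lambda\jap{\lambda(\Phi-t)}^{-N}
\jap{(z-z_*)/\sqrt{h_0}}^{-N}\jap{(\ar-t)/\sqrt{h_0}}^{-N}.
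\end{equation}
Derivatives of $\W g$ obey the same bound with additional powers of $\lambda$.

We write $\Op(b)=b(z,hD_z)$ for the Kohn-Nirenberg quantisation.

\begin{Lem}\label{lem:packet}
Let $S(z,\zeta)$ be real and independent of $\tau$, with bounded derivatives of all orders. Let $g$ be a packet of size $1$ as above, and define $\tilde\rho=(\tilde z,\tilde\zeta)$ and $\tilde\Theta$ by
\begin{equation}\label{eq:map}
\tilde z=z_*-\theta S_\zeta,\qquad\tilde\zeta=\zeta_*+\theta S_z,\qquad
\tilde\Theta=\Theta+\zeta_*\cdot(\tilde z-z_*)+\theta S,
\end{equation}
with $S$ and its derivatives evaluated at $\bar\rho:=(\tilde z,\zeta_*)$.
\begin{enumerate}
\item[$i)$] Suppose that for some $N_0$ and all $j,\nu$,
\[
|(\lambda\partial_\tau)^j(\sqrt{h_0}\,\partial_{z,\zeta})^\nu b|\le C_{j,\nu}A\,\jap{((z,\zeta)-\bar\rho)/\sqrt{h_0}}^{N_0}.
\]
Then $\Op(e^{iS/\hbar}b)g$ is a packet with centre $\tilde\rho$, action $\tilde\Theta$ and size $A$.
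\item[$ii)$] Suppose that $b=b^0(z,\zeta)+\hbar\,b^1(\tau,z,\zeta)$, where $b^0,b^1$ remain bounded under repeated application of $\lambda\partial_\tau$ and $\partial_{z,\zeta}$. Then the new profile is
\[
b^0(\bar\rho)\,\mathcal Nw+\theta\eps\,Ew,
\]
where $E$ is bounded on profiles and $\|\mathcal Nw\|_{(N)}\le(1+C_N\theta)\|w\|_{(N)}$ for all $N$. If $S=0$, then $\mathcal N$ is the identity.
\end{enumerate}
\end{Lem}

\begin{proof}
Substitute $(z,\zeta)=\bar\rho+\sqrt h\,W$ and subtract from $S$ its linear Taylor polynomial at $\bar\rho$. Since $1/\hbar=\theta/h$, the linear terms produce \eqref{eq:map}, and the new profile is
\begin{equation}\label{eq:profile}
(2\pi)^{1-n}\int e^{iZ\cdot\Upsilon+i\theta\vartheta_e(W)}\,b(\bar\rho+eW)\,\widehat w(\tau,\Upsilon)\dd\Upsilon,\qquad e=\sqrt h,
\end{equation}
where
\[
\vartheta_e(W)=\int_0^1(1-v)\,S''(\bar\rho+veW)(W,W)\dd v .
\]
The Hessian of $\vartheta_e$ is $S''(\bar\rho+eW)$, and every $W$-derivative of $\partial_e^j\vartheta_e$ is $O(\jap W^{j+2})$. So Lemma \ref{lem:SIO} applies to \eqref{eq:profile} and to its $\lambda\partial_\tau$-derivatives. This proves $i)$.

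For $ii)$, the contribution of $\hbar b^1$ belongs to $\theta\eps E$ by \eqref{eq:scales}. With $b=b^0$, Lemma \ref{lem:SIO} shows that \eqref{eq:profile} is a smooth family of operators on $\mathscr S$ for $0\le e\le1$. Replacing $e$ by $0$ therefore costs another term $\theta\eps E$.

Finally, $\vartheta_0=q_1(Z)+\Upsilon\cdot\mathsf BZ+q_2(\Upsilon)$ is a real quadratic form, so that
\[
\mathcal Nw(Z)=e^{i\theta q_1(Z)}\big(e^{i\theta q_2(D)}w\big)(Z+\theta\mathsf BZ).
\]
Each of these three operations is independent of $\tau$ and has $L^2$-norm $1+O(\theta)$. Each conjugates the vector $(Z,D_Z)$ by a matrix $I+O(\theta)$. The bound for $\mathcal N$ follows.
\end{proof}

\subsection{A Green operator for one arc}
We now solve the equation along a single arc of a ray, ignoring the boundary condition.

\begin{Lem}\label{lem:Green}
For $0\le X_0\le1/c_1$ and $X\ge0$ there is a symbol $G(X,X_0;\tau,z,\zeta)$, supported in a fixed compact set of $(X,z,\zeta)$, with the following properties, up to negligible errors.
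\begin{enumerate}
\item[$i)$] Let $g$ be a packet of size $1$ and bounded action, whose centre lies in a fixed compact subset of the interior of $\U$. Then
\[
P\Op(G)g=\hbar\,\delta(X-X_0)\,g\quad\text{in }X>0,
\]
the error being measured in $H^{-1}$. For $|t-s_*|\ge C\theta$, the wave $\W\Op(G)g$ and its time derivative are negligible.
\item[$ii)$] $G(0,0)=b_0+e^{iS/\hbar}b_1$, with $b_0,b_1$ as in Lemma \ref{lem:packet} $ii)$. On $\U$,
\[
S=\frac{4\mu^{3/2}}{3\kappa}+O(\theta),\qquad|b_0^0|\sim1,\qquad|b_1^0/b_0^0|=1+O(\theta).
\]
\item[$iii)$] Let one of $X,X_0$ be zero and call the other $\mathsf X$. Given a small constant $\mathsf X_1>0$, one has $G=\sum_{l\ge0}e^{i\varphi_l/\hbar}G_l$, with phases that are uniformly smooth in $(\mathsf X,z,\zeta)$. The term $G_0$ vanishes for $\mathsf X>\mathsf X_1$, and
\[
\varphi_0=\mathsf X\big(\sqrt\mu+O(\mathsf X)+O(\theta)\big).
\]
For $l\ge1$ one has $\varphi_l=\varphi|_{\sigma=\sigma_l}$, where the $\sigma_l$ are $\sqrt{\hbar_0}$-separated points of a fixed compact interval $I\subset(0,\infty)$, and
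\begin{equation}\label{eq:phisigma}
\partial_\sigma\varphi=\mu-\Big(\frac{\mathsf X}{2\sigma}+\frac{\kappa\sigma}2\Big)^2+O(\theta),\qquad
\partial_{\zeta_1}\varphi=-2\sigma+O(\theta).
\end{equation}
Put $A_0:=1$ and $A_l:=\jap{\partial_\sigma\varphi|_{\sigma=\sigma_l}/\sqrt{\hbar_0}}^{-1}$. Then for all $j,\nu,N$,
\[
|(\lambda\partial_\tau)^j(\sqrt{\hbar_0}\,\partial_{z,\zeta})^\nu G_l|\lesssim A_l^N .
\]
\end{enumerate}
\end{Lem}

\begin{proof}
\textbf{Step 1 -- The phase and the amplitude.}
Let $P_\zeta=e^{-iz\cdot\zeta/h}Pe^{iz\cdot\zeta/h}$, so that $P\Op(G)=\Op(P_\zeta G)$. This is an $\hbar$-differential operator in $(X,z)$, smooth in $\theta$, with principal symbol $\Xi^2+Q(X,z,\zeta+\theta\varpi)$. Here $(\Xi,\varpi)$ are dual to $(X,z)$. For bounded $\sigma>0$ we seek an approximate solution of $(\hbar D_\sigma+P_\zeta)\mathsf k=0$ of the form
\[
\mathsf k=(\hbar\sigma)^{-1/2}e^{i\varphi/\hbar}b,\qquad b=\sum_{j<N}\hbar^jb^{(j)} .
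\]

Put $\Pi=\sigma\Xi$ and rescale the time interval $[0,\sigma]$ to $[0,1]$. Hamilton's equations become
\[
\dot X=2\Pi,\quad\dot\Pi=-\sigma^2Q_X,\quad\dot z=\sigma\theta Q_\zeta,\quad\dot\varpi=-\sigma Q_z,
\]
with $X(0)=X_0$ and $\varpi(0)=0$. For $\theta=0$ the map $(\Pi(0),z(0))\mapsto(X(1),z(1))$ equals $(X_0+2\Pi(0)-\kappa\sigma^2,z(0))$. For small $\theta$ it is therefore invertible on any given compact set. So the rays depend smoothly on their endpoint $(X,z)$ and on $(\sigma,X_0,\zeta,\theta)$, up to $\sigma=0$.

The eikonal equation is solved by the action integral
\[
\varphi=\int_0^1\big(\Pi^2/\sigma+\sigma\theta\,\varpi\cdot Q_\zeta-\sigma Q\big).
\]
The function $\Pi$ has mean $(X-X_0)/2$ and differs from it by $\sigma^2$ times a smooth function. Hence
\begin{equation}\label{eq:phi}
\varphi=\frac{(X-X_0)^2}{4\sigma}+\sigma\phi,\qquad
\phi=\mu-\frac{\kappa(X+X_0)}2-\frac{\kappa^2\sigma^2}{12}+O(\theta),
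\end{equation}
with $\phi$ smooth up to $\sigma=0$.

The transport equations are
\[
\big(\partial_\sigma+2\varphi_X\partial_X+\theta Q_\zeta\cdot\partial_z+\mathsf c\big)b^{(j)}=\mathsf Lb^{(j-1)},\qquad b^{(-1)}=0.
\]
Here $\mathsf L$ is a differential operator with smooth coefficients, and $\mathsf c=\varphi_{XX}-1/(2\sigma)+O(\theta)=O(\theta)$. Integrate along the rays, with initial value $1$ for $b^{(0)}$ and $0$ for the other terms. This gives amplitudes that are smooth up to $\sigma=0$, with $b^{(0)}=1+O(\theta)$. Moreover $\mathsf k\to\sqrt{4\pi i}\,\delta(X-X_0)$ as $\sigma\to0$.

\smallskip
\noindent\textbf{Step 2 -- Proof of $i)$.}
Set
\[
G:=\frac i{\sqrt{4\pi i}}\int_0^\infty\tilde\chi(\sigma,X,z,\zeta)\,\mathsf k\dd\sigma,
\]
where $\tilde\chi$ is a product of cut-offs to small neighbourhoods of $[0,C_1]$, $[0,C_1]$ and $\U$. Phases are extended arbitrarily outside these neighbourhoods. Then $P_\zeta G=\hbar\,\delta(X-X_0)$, apart from a negligible remainder and the errors caused by the cut-offs.

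For $C_1$ large, \eqref{eq:phi} gives $\partial_\sigma\varphi\le-1-(X-X_0)^2/(4\sigma^2)$ if $X\ge C_1$ or $\sigma\ge C_1$. So the errors from the first two cut-offs are negligible, by integration by parts in $\sigma$. The errors from the third vanish near the centre of $g$. They are negligible by Lemma \ref{lem:packet} $i)$, applied with $S=\sigma\phi$ and $N_0$ large.

The part of $G$ where $(X-X_0)^2\ge C\sigma$ is also negligible, by integration by parts in $\sigma$. On the rest, $\varphi$ is bounded. Hence $\Op(G)g$ is an integral of packets with arrival times $s_*+O(\theta)$. The last assertion of $i)$ now follows from \eqref{eq:plate}, since $\theta/\sqrt{h_0}\ge\lambda^{1/18}$.

\smallskip
\noindent\textbf{Step 3 -- Proof of $ii)$.}
For $X=X_0=0$ we have $\varphi=\sigma(\mu-\kappa^2\sigma^2/12+O(\theta))$. After the substitution $\sigma=v^2$, the integral extends evenly to $v\in\R$, and stationary phase applies. There are non-degenerate critical points at $\sigma=0$ and at $\sigma=\sigma_*=2\sqrt\mu/\kappa+O(\theta)$, with critical values $0$ and $S$. For $\theta=0$, the leading coefficients of their contributions to $\int\mathsf k\dd\sigma$ have moduli
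\[
\sqrt{\frac\pi\mu}\qquad\text{and}\qquad
\sigma_*^{-1/2}\Big(\frac{2\pi}{\kappa^2\sigma_*/2}\Big)^{1/2}=\sqrt{\frac\pi\mu}.
\]
Since these coefficients are smooth in $\theta$, this proves $ii)$.

\smallskip
\noindent\textbf{Step 4 -- Proof of $iii)$.}
Split the integral smoothly into the parts $\sigma\le2\bar\sigma$ and $\sigma\ge\bar\sigma$, where $\bar\sigma\ll\mathsf X_1$.

The first part is negligible for $\mathsf X>\mathsf X_1$. For $\mathsf X\le\mathsf X_1$ we have $\partial_\sigma(\sigma\phi)\sim1$ on it. Where $\sigma\sim\mathsf X$, substitute $\sigma=\mathsf Xv$. The integral acquires the factor $(\mathsf X/\hbar)^{1/2}$ and the phase
\[
\frac{\mathsf X}\hbar\Big(\frac1{4v}+v\,\phi|_{\sigma=\mathsf Xv}\Big).
\]
This has one non-degenerate critical point, near $v=1/(2\sqrt\mu)$, whose critical value we call $\varphi_0/\hbar$. We obtain $e^{i\varphi_0/\hbar}$ times a symbol that is bounded under $\lambda\partial_\tau$ and $\partial_{z,\zeta}$. This follows from stationary phase if $\mathsf X\ge\hbar$, and is immediate otherwise.

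A dyadic piece $\sigma\sim d$ with $d\not\sim\mathsf X$ is non-stationary and has size
\[
(d/\hbar)^{1/2}\jap{(d+\mathsf X^2/d)/\hbar}^{-N}.
\]
Since $|\varphi_0|\lesssim d+\mathsf X^2/d$, this bound survives multiplication by $e^{-i\varphi_0/\hbar}$ and differentiation. Summing the pieces gives $G_0$.

Cut the second part by a smooth partition of unity into intervals of length $\sim\sqrt{\hbar_0}$ about the points $\sigma_l$. With $\sigma=\sigma_l+\sqrt{\hbar_0}\,v$, the function $(\varphi-\varphi_l)/\hbar_0$ is $v\,\partial_\sigma\varphi(\sigma_l)/\sqrt{\hbar_0}$ plus a function with bounded derivatives. Integration by parts in $v$ gives the bounds for $G_l$. Finally, \eqref{eq:phisigma} follows from \eqref{eq:phi}.
\end{proof}

\section{Boundedness of the transversal portion}\label{sec:trans}

This portion is covered by the classical theory.

\begin{Prop}\label{prop:trans}
Up to a negligible error, the transversal portion is bounded, for all $\x'\in B$, by a single function satisfying \eqref{eq:majorant}.
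\end{Prop}

\begin{proof}
By \eqref{eq:A}, the function $\sigma_2(\A)$ is unchanged by reflections and has bounded logarithmic derivative along unit speed rays. On the rays issued by the source it is initially bounded below in terms of $\theta_0$ and $\delta_0$. Up to time $t_0+1$ these rays therefore meet the boundary at angles bounded below, and only a bounded number of times.

In this situation the parametrix for transversal reflections applies, see \cite{Ch,GM} and \cite[Chapter IX]{Ta}. It states that near $t=t_0$, and before the cut-off $\beta(\tau/\lambda)$ is inserted, the forward solution is the restriction to $\R\times M$ of a finite sum of Lagrangian distributions on an extension of $M$, modulo a smooth function. There is one term for each number of reflections. Each has the same order as the free solution and depends smoothly on parameters.

The dependence on $\x'$ is smooth up to the boundary. Indeed, $|\eta|\le1-\theta_0^2$ on $\supp(1-\Gamma_{\theta_0})$, so for $x\le2\delta_0$ the equation decouples microlocally into two first-order hyperbolic equations in the variable $x$. The source prescribes data for them at $x=a$, and their solutions are smooth in $a$.

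In suitable local coordinates a conic Lagrangian is parametrised by its fibre variables, see \cite[Theorem 21.2.16]{Ho}. Modulo a negligible error, the transversal portion is therefore a finite sum of terms
\[
\int_{\R^n}e^{i(\x\cdot\xi-H(\x',\xi))}\,b(\x,\x',\xi)\dd\xi,
\]
where $H$ is smooth and homogeneous of degree one in $\xi$, and $b$ is bounded in $S^0_{1,0}$ and supported where $|\xi|\sim\lambda$.

Following \cite{SSS}, cut the integral into $O(\lambda^{(n-1)/2})$ cones of aperture $\lambda^{-1/2}$ about unit vectors $\xi_\nu$. By \cite[Chapter IX, \S4]{St}, each piece is bounded by a multiple of
\[
\lambda^{(n+1)/2}\jap{\lambda(\x\cdot\xi_\nu-H(\x',\xi_\nu))}^{-N}\jap{\lambda^{1/2}(\x-\nabla_\xi H(\x',\xi_\nu))}^{-N}.
\]
Take the supremum over $\x'\in B$, raise it to the power $1/4$ and integrate in $\x$. Since $\lambda^{-1}\le r\le\lambda^{-1/2}$, the result is $O(\lambda^{(n+1)/8}\,r\,\lambda^{-(n-1)/2})$. Summation in $\nu$ ends the proof.
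\end{proof}

\section{Boundedness of the multiply reflected portion}\label{sec:reflected}

We first follow one packet through all its reflections.

\begin{Lem}\label{lem:beam}
Let $\rho_0$ lie within $O(\theta)$ of the point $z=0$, $\zeta=(-\mu_0/2,0)$, where $\mu_0\in[1/2,4]$, and let $\Theta_0=O(1)$. There is a function $\Omega_0\ge0$ on $M$, with
\[
\int_M\Omega_0^{1/4}\lesssim r\,\lambda^{1/4-(n-1)/2},
\]
such that the following holds. For each packet $g$ of size $1$, with centre $\rho_0$ and action $\Theta_0+O(r/\theta^2)$, there is a wave $v$ satisfying, up to negligible errors,
\begin{gather*}
\Box v=0\quad\text{and}\quad v|_{\partial M}=\W g\quad\text{for }-1\le t\le t_0,\\
v(-1)=\partial_tv(-1)=0,\qquad|v(t_0)|\le\Omega_0 .
\end{gather*}
\end{Lem}

\begin{proof}
\textbf{Step 1 -- The centres.}
Define $\rho_k=(z_k,\zeta_k)$ and $\Theta_k$ by iterating \eqref{eq:map} with the phase $S$ of Lemma \ref{lem:Green} $ii)$. With $S^0=4\mu^{3/2}/(3\kappa)$ we have
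\[
\rho_{k+1}=\rho_k+\theta\,(-S^0_\zeta,S^0_z)(\rho_k)+O(\theta^2).
\]
This is an Euler scheme with step $\theta$. The exact trajectory from $z=0$, $\zeta=(-\mu_0/2,0)$ stays in $Y=\zeta'=0$, conserves $S^0$, and has $\dot s=4\sqrt\mu/\kappa\sim1$. For $k\lesssim1/\theta$ the points $\rho_k$ stay within $O(\theta)$ of it.

Let $k_1\lesssim1/\theta$ be the first index with $s_{k_1}\ge t_0+1$. By the choice of $\mu_\pm$, the centres remain well inside $\U$ for $k\le k_1+1$. The actions are bounded, and the arrival times satisfy $\ar_{k+1}-\ar_k\sim\theta$.

\smallskip
\noindent\textbf{Step 2 -- The profiles.}
Let $B_0=\Op(b_0)$ and $B_1=\Op(e^{iS/\hbar}b_1)$. We construct packets $g_k$ of size $1$ and centre $\rho_k$ such that, up to negligible errors,
\begin{equation}\label{eq:recursion}
B_0g_0=g,\qquad B_0g_{k+1}=-B_1g_k\quad(0\le k<k_1).
\end{equation}
If $g$ has action $\Theta_0+\Theta'$, then $g_k$ is given the action $\Theta_k+\Theta'$.

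By Lemma \ref{lem:packet} $ii)$, $B_0$ and $B_1$ act on the profile of $g_k$ as $\alpha_k+\theta\eps E_k$ and $\alpha_k'\mathcal N_k+\theta\eps E_k'$. By Lemma \ref{lem:Green} $ii)$, the scalars satisfy $|\alpha_k|\sim1$ and $|\alpha_k'/\alpha_{k+1}|=1+O(\theta)$. Take as profile $\sum_{j<J}\eps^jw_{k,j}$, where $\alpha_0w_{0,0}$ is the profile of $g$, $\alpha_0w_{0,j}=-\theta E_0w_{0,j-1}$ for $j\ge1$, and
\[
\alpha_{k+1}w_{k+1,j}=-\alpha_k'\mathcal N_kw_{k,j}-\theta\big(E_{k+1}w_{k+1,j-1}+E_k'w_{k,j-1}\big),\qquad w_{k,-1}=0.
\]
If the $w_{k,j-1}$ are bounded in all profile norms, then
\[
\|w_{k+1,j}\|_{(N)}\le(1+C_N\theta)\|w_{k,j}\|_{(N)}+C_{N,j}\,\theta .
\]
Since $k_1\lesssim1/\theta$, Gronwall's inequality bounds the $w_{k,j}$ as well. By induction on $j$, the $g_k$ have size $1$. The errors in \eqref{eq:recursion} are packets of size $\eps^J$, and so are negligible.

\smallskip
\noindent\textbf{Step 3 -- The wave.}
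Set
\[
v:=\sum_{k\le k_1}\W\Op\big(G(X,0)\big)g_k .
\]
By Lemma \ref{lem:Green} $i)$, $\Box v$ and the Cauchy data of $v$ at $t=-1$ are negligible. By \eqref{eq:recursion}, the boundary value of $v$ telescopes to $\W g+\W B_1g_{k_1}$. The last term is negligible for $t\le t_0$, by \eqref{eq:plate}.

\smallskip
\noindent\textbf{Step 4 -- The majorant.}
Fix $X$ and apply Lemmas \ref{lem:Green} $iii)$ and \ref{lem:packet} $i)$, recalling that $h\le\hbar$. They show that $\Op(G(X,0))g_k$ is a sum over $l$ of packets of size $A_{k,l}(X)^8$, where $A_{k,l}$ is $A_l$ evaluated at the corresponding point $\bar\rho$. The centres do not depend on $g$. Let $\ar_{k,l}(X)$ be the arrival times when $\Theta'=0$.

In \eqref{eq:plate}, a non-zero $\Theta'$ only shifts $t$ by $O(r)$, and $r\le\sqrt{h_0}$. Let $\Omega_0$ be the sum over $k,l$ of the bounds \eqref{eq:plate} at time $t_0$, each weighted by $CA_{k,l}^8$ and maximised over these shifts. Integration in $s$ gives a factor $r$, integration in $y'$ gives $\lambda^{-(n-2)/2}$, and $\mathrm dx=\theta^2\dd X$. Thus
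\begin{equation}\label{eq:Omega0}
\int_M\Omega_0^{1/4}\lesssim\lambda^{1/4}\,r\,\lambda^{-(n-2)/2}\,\theta^2\sum_kI_k,
\end{equation}
where
\[
I_k:=\sum_l\int A_{k,l}(X)^2\,\jap{(\ar_{k,l}(X)-t_0)/\sqrt{h_0}}^{-2}\dd X
\]
and the $l$-th integral is over the support of $G_l$. We claim that
\begin{equation}\label{eq:Ik}
I_k\lesssim\int_{|u|\le C}\jap{(\ar_k+\theta u-t_0)/\sqrt{h_0}}^{-2}\dd u .
\end{equation}

By \eqref{eq:map},
\[
u:=(\ar_{k,l}-\ar_k)/\theta=-\partial_{\zeta_1}\varphi_l(\rho_k)+O(\theta).
\]
For $l=0$ this is $X(\mu^{-1/2}+O(X)+O(\theta))$. So $\partial_Xu\sim1$ on $[0,\mathsf X_1]$, if $\mathsf X_1$ is small, and this term satisfies \eqref{eq:Ik}.

For $l\ge1$, the integrand changes by a bounded factor when $\sigma_l$ moves by $O(\sqrt{\hbar_0})$. We may therefore replace $\sum_l$ by $\hbar_0^{-1/2}\int_I\mathrm d\sigma$. By \eqref{eq:phisigma}, the map $(\sigma,X)\mapsto(u,\partial_\sigma\varphi)$ differs by $O(\theta)$ in $C^1$ from
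\[
(\sigma,X)\mapsto\Big(2\sigma,\ \mu(\rho_k)-\Big(\frac X{2\sigma}+\frac{\kappa(s_k)\sigma}2\Big)^2\Big).
\]
The $X$-derivative of the second component is at most $-c_0/2$. So both maps are uniformly bi-Lipschitz on $I\times[0,C]$. In the new variables, the integral of $A_{k,l}^2$ over the second coordinate is $O(\sqrt{\hbar_0})$, and \eqref{eq:Ik} follows.

Since the $\ar_k$ are $c\theta$-separated, \eqref{eq:Ik} gives $\sum_kI_k\lesssim\sqrt{h_0}/\theta$. Insert this in \eqref{eq:Omega0} and use $\theta\sqrt{h_0}=\lambda^{-1/2}$.
\end{proof}

\begin{Prop}\label{prop:reflected}
For each dyadic $\theta\in(\theta_*,\theta_0]$ there is a function $\Omega_\theta$ with
\[
\int_M\Omega_\theta^{1/4}\lesssim\theta\,r\,\lambda^{(n+1)/8},
\]
such that $|\E f[\Gamma_\theta-\Gamma_{\theta/2}]|\le\Omega_\theta$ for all $\x'\in B$, up to an error that is negligible in $L^2$.
\end{Prop}

\begin{proof}
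\textbf{Step 1 -- Decomposition of the source.}
On the support of $\Gamma_\theta-\Gamma_{\theta/2}$ write $\eta=(1-\theta^2\mu_0/2)\omega$, with $\mu_0\in[1/2,4]$ and $\omega\in\mathbb S^{n-2}$. Take a partition of unity of mesh $\sqrt{h_0}$ in $\mu_0$ and of mesh $\lambda^{-1/2}$ in $\omega$. It cuts $\Gamma_\theta-\Gamma_{\theta/2}$ into bump functions $\Gamma^\iota$, indexed by their centres $\iota=(\mu_0,\omega)$. Each is adapted to a box with radial side $\theta\lambda^{-1/2}$ and other sides $\lambda^{-1/2}$. These boxes have unit size in the variable $\Upsilon$.

Fix $\iota$ and use the Fermi coordinates of the geodesic with initial direction $\omega$. By the Gauss lemma, $\omega\cdot y=s+O(|y'|^2)$. The component of $y$ orthogonal to $\omega$ is a smooth invertible matrix times $y'$. Since $y'=\tau^{-1/2}Z'$, the factor $e^{i\tau O(|y'|^2)}$ can be absorbed in a profile. The box has volume $\sim\theta\lambda^{-(n-1)/2}$, and $(\tau\theta)^2\hbar=\tau/\theta$. Hence
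\begin{equation}\label{eq:source}
f[\Gamma^\iota]_\tau=\lambda^{(n-1)/2}\,e^{i\tau s}\,(\tau\theta)^2\,\hbar\,\delta(X-X_0)\,g^\iota,\qquad X_0=a/\theta^2,
\end{equation}
where $g^\iota$ is a packet of size $1$, with centre $z=0$, $\zeta=(-\mu_0/2,0)$ and action $O(r/\theta^2)$.

\smallskip
\noindent\textbf{Step 2 -- The first impact.}
By \eqref{eq:P}, \eqref{eq:source} and Lemma \ref{lem:Green} $i)$, the wave $v^\iota=\W\Op(G(X,X_0))g^\iota$ solves $\lambda^{(n-1)/2}\Box v^\iota=f[\Gamma^\iota]$, up to a negligible error. It is negligible at $t=-1$, and also at $t=t_0$ because $\theta_0\ll t_0$. Its boundary value is $\sum_l\W g^{\iota,l}$, where
\[
g^{\iota,l}=\Op(e^{i\varphi_l/\hbar}G_l)g^\iota
\]
is a packet of size $A_{\iota,l}^8$. As before, $A_{\iota,l}$ is $A_l$ evaluated at $\bar\rho$.

As $\x'$ ranges over $B$, $X_0$ varies by $O(r/\theta^2)$, which is $O(\sqrt{\hbar_0})$ since $r\le\lambda^{-3/4}$. So $A_{\iota,l}$ changes by a bounded factor, and we freeze it at the centre of $B$. By \eqref{eq:map}, the action of $g^{\iota,l}$ varies by $O(r/\theta^2)$, and its centre by $O(r/\theta)=O(\sqrt{h_0})$.

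A displacement $d=O(\sqrt{h_0})$ of the centre of a packet can be absorbed in its profile, at the cost of changing the action by $O(d)$. We may thus give $g^{\iota,l}$ a centre independent of $\x'$, and an action that varies by $O(r/\theta^2)$.

Lemma \ref{lem:beam} now provides waves $v^{\iota,l}$ with boundary values $\W g^{\iota,l}$, and majorants $A_{\iota,l}^8\Omega_0^{\iota,l}$ that do not depend on $\x'$. The errors on the boundary are negligible with their derivatives, so they can be extended to $M$ and subtracted. By \eqref{eq:energy} with $k=0$, the wave $\lambda^{(n-1)/2}(v^\iota-\sum_lv^{\iota,l})$ differs negligibly from the forward solution on $[-1,t_0]$. We may therefore take
\[
\Omega_\theta:=\lambda^{(n-1)/2}\sum_{\iota,l}A_{\iota,l}^8\,\Omega_0^{\iota,l}.
\]

\smallskip
\noindent\textbf{Step 3 -- Summation.}
Fix $\omega$ and $l\ge1$. By \eqref{eq:phisigma}, the derivative of $\partial_\sigma\varphi(\bar\rho)$ with respect to $\mu_0$ is $1+O(\theta)$. Hence $\sum_{\mu_0}A_{\iota,l}^2\lesssim(\hbar_0/h_0)^{1/2}$. There are $O(\hbar_0^{-1/2})$ such $l$, and the term $l=0$ contributes $O(h_0^{-1/2})$. Summing over $\omega$, we get
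\[
\sum_{\iota,l}A_{\iota,l}^2\lesssim\lambda^{(n-2)/2}h_0^{-1/2}=\theta\lambda^{(n-1)/2}.
\]
Consequently
\[
\int_M\Omega_\theta^{1/4}\lesssim\lambda^{(n-1)/8}\cdot\theta\lambda^{(n-1)/2}\cdot r\lambda^{1/4-(n-1)/2}=\theta\,r\,\lambda^{(n+1)/8}.\qedhere
\]
\end{proof}

\section{Boundedness of the gliding portion}\label{sec:gliding}

No parametrix is needed here. We show that the wave stays within distance $\theta^2$ of a set of codimension two. The starting point is an estimate for the degenerate elliptic operator $\A$.

\begin{Lem}\label{lem:Tricomi}
For $u\in H^3(M)$ one has $\|xu\|_{H^2}^2\lesssim\|\A u\|^2+\|u\|_{H^1}\|u\|_{H^2}$.
\end{Lem}

\begin{proof}
Thanks to the factor $x$, the following integrations by parts have no boundary terms. By \eqref{eq:A},
\[
\operatorname{Re}\langle\A v,xv\rangle\ge c\|x\nabla v\|^2-C\|v\|\|v\|_{H^1}.
\]
For a smooth vector field $V$ we also have
\[
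\langle\A Vu,xVu\rangle=\langle\A u,V^*(xVu)\rangle+O(\|u\|_{H^1}\|u\|_{H^2}),
\]
and $\|V^*(xVu)\|\lesssim\|xu\|_{H^2}+\|u\|_{H^1}$. Take $v=Vu$, sum over a spanning family of vector fields, and absorb $\|xu\|_{H^2}$.
\end{proof}

\begin{Prop}\label{prop:gliding}
Under the assumptions \eqref{eq:gliding},
\[
\|\E f[\Gamma]\|_{L^1}\lesssim\lambda^{n/2}\theta^{5/2}\log\lambda\sim\lambda^{(n-1)/2-1/18}\log\lambda .
\]
\end{Prop}

\begin{proof}
We shall often use that $\lambda\theta^4\gtrsim\lambda^{1/9}$. Fix a cut-off $\chi_1(x)$, equal to $1$ near $x=0$ and supported where $\chi_0=1$.

\smallskip
\noindent\textbf{Step 1 -- Smoothing the source.}
Write $f[\Gamma]=\delta(x-a)F(t,y)$. Apart from the factor $\chi$ and the translation by $\bar y$, the Fourier transform of $F$ is $O(\lambda)$ and is supported where $\tau\sim\lambda$ and $||\eta|-\tau|\lesssim\lambda\theta^2$. Each of its derivatives gains $(\lambda\theta^2)^{-1}$. Hence $F$ is negligible outside $|t|+|y|\lesssim\theta^2$. On this set, the symbol of $\partial_t^2+\Lambda^2$ is $O(\lambda^2\theta^2)$ at the frequencies of $F$. Plancherel's theorem in $y$ gives
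\[
\|\partial_{t,y}^\nu(\partial_t^2+\Lambda^2)^jF(t)\|\lesssim\lambda^{(n+1)/2+|\nu|}(\lambda\theta)^{2j}\,\mathsf p(t),\qquad
\mathsf p(t):=\lambda\theta^2\jap{\lambda\theta^2t}^{-N}.
\]

Let $\mathsf g(x)$ be the Dirichlet Green function of $D_x^2+(\lambda\theta)^2$ on the half-line, with pole at $a$. Then $\|\mathsf g\|_{H^k}\lesssim(\lambda\theta)^{k-3/2}$ for $k=0,1$. It is negligible outside $x\lesssim\theta^2$, so we may truncate it to the region where $\chi_1=1$. Up to a negligible error,
\[
f[\Gamma]=\Box(\mathsf gF)+\theta^{1/2}\lambda^{n/2}f',\qquad
f':=\theta^{-1/2}\lambda^{-n/2}\,\mathsf g\cdot\big((\lambda\theta)^2-\partial_t^2-R\big)F .
\]
The operator $R-\Lambda^2$ is $x$ times a tangential operator of order two, plus one of order one. Moreover, $f'$ has tangential frequencies $\sim\lambda$, modulo negligible terms. It follows that
\begin{equation}\label{eq:f'}
\|\Box_0^jf'(t)\|_{H^{k-1}}\lesssim\lambda^k(\lambda\theta)^{2j}\,\mathsf p(t),\qquad j=0,1,\quad k=0,1,2 .
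\end{equation}

By \eqref{eq:E}, $\E\Box(\mathsf gF)=0$. So if $u$ is the forward solution of $\Box u=f'$, it suffices to prove
\begin{equation}\label{eq:goal}
\|u(t_0)\|_{L^1}\lesssim\theta^2\log\lambda .
\end{equation}
Since $f'$ vanishes on $\partial M$, \eqref{eq:energy} and \eqref{eq:f'} give $\|u(t)\|_{H^k}\lesssim\lambda^k$ for $k=0,1,2$ and all $t$. The function $u$ is negligible for $t\le-1$, its time frequencies $\tau$ lie in $[\lambda/2,2\lambda]$, and $u(t)\in H^3$ by elliptic regularity. Whatever we prove for $u$ also holds for $(\lambda^{-1}\partial_t)^ju$, $j\in\mathbb Z$, because this only changes $\beta$. Below, $t$ ranges over a bounded interval.

\smallskip
\noindent\textbf{Step 2 -- Concentration near the boundary.}
We have $\A u=f'-\Box_0u$. Since $\lambda^{3/2}\lesssim\lambda^2\theta^2$, Lemma \ref{lem:Tricomi} and \eqref{eq:f'} give
\[
\|xu\|_{H^2}\lesssim\|\Box_0u\|+\lambda^2\theta^2 .
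\]
The function $\Box_0u$ vanishes on $\partial M$ and solves $\Box\,\Box_0u=\Box_0f'-[L,\A]u$. By \eqref{eq:A},
\[
\|[L,\A]u\|_{H^{-1}}\lesssim\|xu\|_{H^2}+\|u\|_{H^1}.
\]
So \eqref{eq:energy} with $k=0$ and Gronwall's inequality yield
\begin{equation}\label{eq:Box0}
\|\Box_0u(t)\|+\|xu(t)\|_{H^2}\lesssim\lambda^2\theta^2 .
\end{equation}

Apply this to $\tilde u=-\lambda^2\partial_t^{-2}u$, for which $u=\lambda^{-2}(L\tilde u-\Box\tilde u)$. We obtain $\|xu\|\lesssim\theta^2$. By interpolation,
\begin{equation}\label{eq:xu}
\|xu(t)\|_{H^k}\lesssim\lambda^k\theta^2,\qquad k=0,1,2 .
\end{equation}

\smallskip
\noindent\textbf{Step 3 -- Concentration along the boundary.}
Let $v=\chi_1u$, so that $(\partial_t^2+\Lambda^2)v=\chi_1\Box_0u$. Let $\tilde\beta\in C_c^\infty(0,\infty)$ equal $1$ on $[1/8,8]$. After a smooth cut-off to $\lambda/4\le\tau\le4\lambda$, the multipliers
\[
\frac\lambda{\tau+\Lambda}\qquad\text{and}\qquad\frac{\lambda^2(1-\tilde\beta(\Lambda/\lambda))}{\Lambda^2-\tau^2}
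\]
are convolutions in $t$ with kernels of operator norm $O(\lambda\jap{\lambda t}^{-N})$. Also $\|\Box_0u(t)\|\lesssim\lambda^2$ for all $t\in\R$. So \eqref{eq:Box0} implies
\begin{equation}\label{eq:half}
\|(\partial_t+i\Lambda)v\|\lesssim\lambda\theta^2,\qquad\|(1-\tilde\beta(\Lambda/\lambda))v\|\lesssim\theta^2 .
\end{equation}

Take $\phi\in C^\infty(\partial M)$ with $\phi(y_0)=0$, and put $J(t)=e^{-it\Lambda}\phi\,e^{it\Lambda}$. By Egorov's theorem, $J$ is a pseudodifferential operator of order zero on $\partial M$. It preserves the Dirichlet condition and commutes with $D_x$ and with $\partial_t+i\Lambda$. Therefore
\[
\Box Jv=Jf'+J[D_x^2,\chi_1]u-2i[\Lambda,J](\partial_t+i\Lambda)v+[R-\Lambda^2,J]v .
\]
By \eqref{eq:xu} and \eqref{eq:half}, the last three terms are $O(\lambda\theta^2)$ in $L^2$. The first is $O(\lambda\theta^2\mathsf p(t))$, because $\|J(t)-\phi\|\lesssim|t|$ and $f'$ is negligible outside $|t|+|y|\lesssim\theta^2$.

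Now \eqref{eq:energy} with $k=1$ gives $\|\partial_t(Jv)\|\lesssim\lambda\theta^2$, and hence $\|J\partial_tv\|\lesssim\lambda\theta^2$. Applying this to $\lambda\partial_t^{-1}u$, we get $\|Jv\|\lesssim\theta^2$. Using finitely many functions $\phi$, we conclude that
\begin{equation}\label{eq:moment}
\|\dist(y,y_0)\,e^{it_0\Lambda}v(t_0)\|\lesssim\theta^2 .
\end{equation}

\smallskip
\noindent\textbf{Step 4 -- The $L^1$ bound.}
Let $\Sigma(y)$ be the set of endpoints of the geodesics of $\partial M$ of length $t_0$ that start at $y$. It is a smooth image of $\mathbb S^{n-2}$, and depends on $y$ in a Lipschitz manner. Since $e^{-it_0\Lambda}$ is a Fourier integral operator on a closed manifold, the kernel of $e^{-it_0\Lambda}\tilde\beta(\Lambda/\lambda)$ at $(y,\tilde y)$ is negligible when $\dist(y,\Sigma(\tilde y))\ge\theta^2$.

For dyadic $d$ with $\theta^2\le d\ll1$, let
\[
M_d:=\{x\le d,\ \dist(y,\Sigma(y_0))\le Cd\},\qquad\text{so that}\quad|M_d|\lesssim d^2 .
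\]
Split $e^{it_0\Lambda}v(t_0)$ according to whether $\dist(y,y_0)\le d$ or not. Then \eqref{eq:xu}, \eqref{eq:half} and \eqref{eq:moment} give
\[
\|u(t_0)\|_{L^2(M\setminus M_d)}\lesssim\theta^2/d .
\]
By the Cauchy-Schwarz inequality, each of the $O(\log\lambda)$ sets $M_{2d}\setminus M_d$ contributes $O(\theta^2)$ to $\|u(t_0)\|_{L^1}$. So do $M_{\theta^2}$ and the complement of the largest $M_d$. This proves \eqref{eq:goal}.
\end{proof}

The proof of Theorem \ref{thm:kernel} is now complete.

\section{Regularity on Besov-Lipschitz, Hardy and Lebesgue spaces}\label{sec:reg}

Let $B$ be as in Theorem \ref{thm:kernel}. Suppose that $f$ is supported in $B$, with $\|f\|_{L^1}\le1$ and $\|T_\lambda f\|\lesssim r^{-n/2}$. By \eqref{eq:rest}, the function $(|T_\lambda f|-\Omega)_+$ has $L^1$-norm $O(\lambda^{(n-1)/2-1/20})$. By H\"older's inequality and \eqref{eq:majorant},
\[
\|\min(|T_\lambda f|,\Omega)\|_{L^1}\le\Big(\int_M\Omega^{1/4}\Big)^{4/7}\|T_\lambda f\|^{6/7}
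\lesssim\lambda^{(n-1)/2}(\lambda r)^{(4-3n)/7}.
\]
Since $n\ge2$, it follows that
\begin{equation}\label{eq:bump}
\|T_\lambda f\|_{L^1}\lesssim\lambda^{(n-1)/2}\big((\lambda r)^{-2/7}+\lambda^{-1/20}\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:Besov}]
By \eqref{eq:heat}, $\|T_\lambda\|_{L^1\to L^2}\lesssim\lambda^{n/2}$. So \eqref{eq:bump} with $r=1/\lambda$ applies to every normalised $L^1$-function supported in a ball of that radius. A partition of $M$ gives $\|T_\lambda\|_{L^1\to L^1}\lesssim\lambda^{(n-1)/2}$. The other values of $p$ follow by duality and interpolation with $L^2$.

For the Besov-Lipschitz estimate, write $e^{it\sqrt L}\psi_j(\sqrt L)$ as the sum of the operators $e^{it\sqrt L}\psi_k(\sqrt L)\psi_j(\sqrt L)$ with $|k-j|\le1$. The operator $e^{it\sqrt L}\psi_0(\sqrt L)$ has a smooth kernel, and those with $k\ge1$ are of the form $T_\lambda$.
\end{proof}

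\begin{proof}[Proof of Theorem \ref{thm:Lp}]
Let $\at$ be an atom supported in a ball of radius $r$. We claim that
\begin{equation}\label{eq:atom}
\lambda^{-(n-1)/2}\|T_\lambda\at\|_{L^1}\lesssim\min\big(\lambda r,(\lambda r)^{-2/7}\big)+\lambda^{-1/20}.
\end{equation}
For $\lambda^{-1}\le r\le\lambda^{-3/4}$ this is \eqref{eq:bump}. If $r>\lambda^{-3/4}$, or if $\at$ is constant, cut $\at$ into $O((r\lambda^{3/4})^n)$ pieces supported in balls of radius $\lambda^{-3/4}$. After multiplication by $c(r\lambda^{3/4})^n$, each piece satisfies the hypotheses of \eqref{eq:bump}. The left-hand side of \eqref{eq:atom} is then $O(\lambda^{-1/20})$.

If $r<\lambda^{-1}$, write $T_\lambda=T_\lambda'e^{-L/\lambda^2}$, where $T_\lambda'$ has the same form as $T_\lambda$. The cancellation of $\at$ and \eqref{eq:heat} give $\|e^{-L/\lambda^2}\at\|_{L^1}\lesssim\lambda r$ by duality. Theorem \ref{thm:Besov} then completes the proof of \eqref{eq:atom}.

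Now let $\operatorname{Re}z=(n-1)/2$. Modulo an operator with a smooth kernel, $e^{it\sqrt L}L^{-z/2}$ is a sum over dyadic $\lambda$ of operators $\lambda^{-(n-1)/2}T_\lambda$. The derivatives of the corresponding functions $\beta$ grow polynomially in $\operatorname{Im}z$. Each partial sum is bounded on $L^1$, and by \eqref{eq:atom} the partial sums are uniformly bounded on atoms. Hence
\[
\|e^{it\sqrt L}L^{-z/2}\|_{\mathcal H^1\to L^1}\lesssim\jap{\operatorname{Im}z}^{C}.
\]
For $\operatorname{Re}z=0$ the operator is unitary on $L^2$. Analytic interpolation between $\mathcal H^1$ and $L^2$, see \cite[Theorem E]{CW}, gives the theorem for $1<p\le2$. The case $p>2$ follows by duality.
\end{proof}

\section{Sharpness of the results}\label{sec:sharp}

The usual example of a spherical wave shows that $m(p)$ cannot be lowered. Let $\x_0$ be an interior point, and let $t>0$ be smaller than both its distance to $\partial M$ and its injectivity radius. Suppose that $e^{it\sqrt L}L^{-m/2}$ is bounded on $L^p$ for some $m\ge0$. By complex conjugation, so is $\cos(t\sqrt L)L^{-m/2}$, and by duality we may assume that $p\le2$.

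In normal coordinates at $\x_0$, let $f_\lambda(\x)=\phi(\lambda\x)$, where $\phi\in C_c^\infty(\R^n)$ is radial and non-zero. Interpolation between integer powers of $L$ gives $\|L^{m/2}f_\lambda\|_{L^p}\lesssim\lambda^{m-n/p}$.

By finite speed of propagation, the wave $\cos(t\sqrt L)f_\lambda$ has not reached the boundary when $\lambda$ is large. The Hadamard parametrix shows that it has size $\gtrsim\lambda^{-(n-1)/2}$ on a shell of width $\sim\lambda^{-1}$ near the sphere of radius $t$. Thus
\[
\lambda^{-(n-1)/2-1/p}\lesssim\lambda^{m-n/p}
\]
for all large $\lambda$, which forces $m\ge m(p)$.

\end{document}
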